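\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{example}[defn]{Example}

\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}

\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\wS}{\widetilde{S}}

\begin{document}
\title{Hyperbolic volume and the stable coefficients of the colored Jones polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The colored Jones polynomial of a $+$-adequate link has a tail of stable coefficients. For several special families of links, the second of these coefficients is known to bound the hyperbolic volume from below. We show that it gives a linear lower bound for \emph{every} hyperbolic $+$-adequate link, and that each coefficient of the tail is bounded in terms of the volume. For positive links we prove the bound with the optimal constant, the volume of the regular ideal octahedron. Both results rest on a topological description of the second coefficient.
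\end{abstract}

\maketitle

\section{Introduction}

The colored Jones polynomial of a link $K\subset S^3$ is a sequence of Laurent polynomials $J^n_K(q)$, $n\geq 2$. It is defined algebraically, and a central problem in quantum topology is to find out what it records about the geometry of $S^3\setminus K$. The most concrete answers come from its extreme coefficients.

Suppose that $K$ is $+$-adequate. Then the lowest coefficients of the reduced colored Jones polynomial stabilize as $n$ grows \cite{DL06, Arm13, GL15}. They form a power series, the \emph{tail}, which we normalize to have constant term $1$:
\[ T_K(q)=1\pm \beta_K\, q+\cdots,\qquad \beta_K\geq 0. \]
The integer $\beta_K$ is already visible in the ordinary Jones polynomial, as the absolute value of its second coefficient. Lee \cite{Lee} showed that for a diagram which is not $+$-adequate, the coefficients in the corresponding positions vanish. Lee and van der Veen \cite{LV} found knots for which even the first nonzero coefficient fails to stabilize. The semi-adequate links are therefore the natural setting in which to ask what the tail measures.

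For alternating knots, Dasbach and Lin \cite{DL07} used work of Lackenby \cite{Lac04} to bound the hyperbolic volume in terms of the second coefficients at the two ends of the Jones polynomial. Futer, Kalfagianni, and Purcell devoted the monograph \cite{FKP13} to extending the lower bound to semi-adequate links. For a prime $+$-adequate diagram of a hyperbolic link they proved
\begin{equation}\label{eq:fkp}
\vol(S^3\setminus K)\ \geq\ v_8\,\bigl(\beta_K-1-\|E_c\|\bigr),
\end{equation}
where $v_8=3.6638\ldots$ is the volume of the regular ideal octahedron. The correction term $\|E_c\|$ counts certain product discs and depends on the diagram. Because of it, \eqref{eq:fkp} does not bound the volume by the Jones polynomial alone. The problem of controlling this term, and the broader question of whether Jones coefficients coarsely measure volume, are raised in \cite[Chapter 10]{FKP13}. As far as we know, bounds without a correction have been obtained only under extra hypotheses. These cover alternating links, Montesinos links \cite{FKP13, FP16}, highly twisted diagrams \cite{FKP08}, and diagrams whose two-edge loops lie in twist regions \cite{FKP13, Gia15}. Our main result needs no such hypothesis.

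\begin{thm}\label{thm:main}
There is a constant $C>0$ such that every hyperbolic $+$-adequate link $K$ satisfies
\[ \beta_K\ \leq\ C\cdot \vol(S^3\setminus K). \]
\end{thm}

In Section \ref{sec:tail} we deduce that the volume controls the entire tail: for each $k$, the first $k$ coefficients of $T_K(q)$ take only finitely many values on links of bounded volume. For positive links we remove the correction term from \eqref{eq:fkp} with no loss in the constant.

\begin{thm}\label{thm:positive}
Every hyperbolic positive link $K$ satisfies
\[ \vol(S^3\setminus K)\ \geq\ v_8\,(\beta_K-1). \]
\end{thm}

The constant $v_8$ cannot be increased, see Example \ref{ex:sharp}. The constant in Theorem \ref{thm:main} comes from the J{\o}rgensen--Thurston theorem and is far from optimal. We do not know whether Theorem \ref{thm:positive} holds for all $+$-adequate links. Our proof uses the orientability of the state surface.

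Behind these bounds is a topological interpretation of $\beta_K$. The terms in it are defined in Section \ref{sec:prelim}.

\begin{thm}\label{thm:homology}
Let $S$ be the state surface of a connected $+$-adequate diagram of a link $K$, and let $M_S$ be its exterior. The classes of annuli and product discs span a subspace of codimension exactly $\beta_K$ in $H_2(M_S,\partial M_S;\Q)$.
\end{thm}

This is a quantitative counterpart of the theorem of \cite{FKP13} that $S$ is a fiber if and only if $\beta_K=0$. The estimate \eqref{eq:fkp} uses the Euler characteristic of the guts of $M_S$, which drops when the guts fall into several pieces and is zero for a solid torus. Theorem \ref{thm:homology} says that $\beta_K$ measures their homology instead.

Several ideas in the proofs come from earlier work. Lemma \ref{lem:atom} is a variant of Lackenby's analysis of checkerboard surfaces \cite{Lac04}, and Lemma \ref{lem:sum} follows Gabai's way of cutting discs along a summing sphere \cite{Gab83}. The count in Section \ref{sec:main} is that of Kneser and Haken. For orientable surfaces, the homology of the guts appears in the work of Juh\'asz \cite{Juh10} and of Agol and Zhang \cite{AZ}. Agol \cite{Ago10} changed an essential surface in order to enlarge its guts, as we do in Section \ref{sec:positive}.

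Taking mirror images gives the corresponding statements for $-$-adequate and negative links, with the highest coefficients in place of the lowest.

\section{Preliminaries}\label{sec:prelim}

Homology has rational coefficients throughout.

\subsection{Semi-adequate links and the tail}

Let $D$ be a connected diagram of a link $K$. At each crossing choose the $+$-resolution, the one with coefficient $A$ in the Kauffman bracket. The all-$+$ state graph $\G$ has a vertex for each resulting circle and an edge for each crossing. The diagram is \emph{$+$-adequate} if $\G$ has no loops, and a link is $+$-adequate if it has such a diagram. The \emph{reduced graph} $\G'$ is obtained by identifying all edges that join the same pair of vertices.

For a $+$-adequate link, the first $n$ coefficients of the reduced polynomial of color $n$ agree up to an overall sign with those of $T_K(q)$ \cite{Arm13}. By \cite{DL06, Sto11},
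\begin{equation}\label{eq:beta}
\beta_K=b_1(\G').
\end{equation}

The \emph{state surface} $S$ consists of disjoint discs below the projection plane, one bounded by each state circle, and a half-twisted band at each crossing. It retracts to $\G$, so there is a surjection
\[ \kappa\colon H_1(S)\to H_1(\G'). \]
If $D$ is positive, then the $+$-resolution is the oriented one. In that case $\G$ is bipartite, $D$ is $+$-adequate, and $S$ is a Seifert surface.

\subsection{Spanning surfaces and Murasugi sums}

Let $S\subset S^3$ be any compact connected surface with boundary a nonempty link $K$, and let $M_S$ be the closure of the complement of a regular neighborhood of $S$. We regard $K$ as lying in $\partial M_S$. Cutting $\partial M_S$ along $K$ gives a double cover $\wS$ of $S$. By Alexander duality, taking the boundary and projecting to $S$ gives an isomorphism
\[ H_2(M_S,\partial M_S)\cong H_1(S),\qquad E\mapsto [E]. \]

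\begin{defn}\label{defn:small}
Let $(E,\partial E)\to (M_S,\partial M_S)$ be a map of a compact oriented surface whose boundary crosses $K$ transversely $p$ times. Its \emph{index} is $\chi(E)-p/2$. We call $E$ \emph{small} if it is a disc with $p\leq 2$ or an annulus with $p=0$.

A \emph{product disc} is a disc with $p=2$. A small annulus is \emph{essential} if it is $\pi_1$-injective and a spanning arc is not homotopic into $\wS$ relative to its endpoints. The surface $S$ is \emph{essential} if there is no disc with $p=1$, and the boundary of every disc with $p=0$ is null-homotopic in $\wS$.
\end{defn}

Small surfaces need not be embedded. A connected surface with boundary is small exactly when its index is nonnegative.

Recall that $S$ is a \emph{Murasugi sum} of $S_1$ and $S_2$ if $S=S_1\cup S_2$, the two pieces lie on opposite sides of a sphere, and each meets the sphere exactly in the disc $S_1\cap S_2$. Then $H_1(S)=H_1(S_1)\oplus H_1(S_2)$.

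For a connected plane graph $G$ without loops, let $S_G$ be the checkerboard surface of the alternating diagram whose all-$+$ state graph is $G$. We call $S_B$ an \emph{atom} if $B$ is simple, is $2$-connected, and has at least three vertices.

\begin{lem}\label{lem:decompose}
The state surface of a connected $+$-adequate diagram is an iterated Murasugi sum of discs, Hopf bands, and atoms. The map $\kappa$ vanishes on the homology of each Hopf band, and it takes the direct sum of the homology groups of the atoms isomorphically onto $H_1(\G')$.
\end{lem}

\begin{proof}
The state circles divide the projection sphere into regions. The state surface is a Murasugi sum, along its discs, of the surfaces $S_G$, where $G\subset\G$ consists of the edges in one region \cite{Oza11}.

Suppose that $G=G_1\cup G_2$, where $G_1\cap G_2$ is a vertex or a closed edge. Suppose also that some circle meets $G$ exactly in $G_1\cap G_2$ and separates the rest of $G_1$ from the rest of $G_2$. We claim that $S_G$ is a Murasugi sum of $S_{G_1}$ and $S_{G_2}$. For a vertex this is clear. For an edge, rotate the two discs at its ends through a quarter turn about the edge, in opposite directions. This undoes the half twist and puts the two discs and the band into the vertical sphere over the circle. The remaining bands of $G_1$ and $G_2$ lie on opposite sides of that sphere.

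If $G$ has a cut vertex, we split there. Otherwise, suppose that $G$ has two parallel edges $e,e'$ and at least one other edge. Choose a disc $\Delta$ bounded by $e\cup e'$ that does not contain all of $G$. Let $G_1=G\cap\Delta$, and let $G_2$ consist of $e$ and the edges outside $\Delta$. Both graphs have fewer edges than $G$. The process ends with single vertices or edges, bigons, and simple $2$-connected graphs. These give discs, Hopf bands, and atoms.

In every splitting, including those at the state circles, the reduced graph is the union of the two reduced graphs along a vertex or an edge. Hence $\kappa$ is the direct sum of the corresponding maps for the two summands.
\end{proof}

\subsection{Two facts from hyperbolic geometry}

Let $X$ be the exterior of a hyperbolic link.

\begin{thm}[Agol--Storm--Thurston {\cite[Theorem 9.1]{AST07}}]\label{thm:ast}
Let $S\subset X$ be an orientable, incompressible, boundary-incompressible surface, and let $N$ be $X$ cut along $S$. Let $W$ be the union of the $I$-bundles of negative Euler characteristic in the characteristic submanifold of $N$ relative to the two copies of $S$. Then
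\[ \vol(X)\geq v_8\,\bigl(\chi(W)-\chi(S)\bigr). \]
\end{thm}

Here $\chi(S)-\chi(W)$ is the Euler characteristic of the guts of $N$.

\begin{thm}[J{\o}rgensen--Thurston, see \cite{KR11}]\label{thm:jt}
There is a universal constant $C_0$ with the following property. One can remove from $X$ tubular neighborhoods of finitely many disjoint simple closed geodesics so that the remaining manifold $X^\circ$ has a triangulation with at most $C_0\vol(X)$ tetrahedra.
\end{thm}

The interior of $X^\circ$ is again hyperbolic \cite{Koj88}. In particular $X^\circ$ is irreducible and has incompressible boundary.

\section{Proof of Theorem \ref{thm:homology}}\label{sec:homology}

\subsection*{Strategy}
We show that the classes of small surfaces span the kernel of $\kappa$. Lemma \ref{lem:atom} shows that every small surface in the exterior of an atom is null-homologous. Lemma \ref{lem:sum} shows that a Murasugi sum creates no new classes. Only the Hopf bands of Lemma \ref{lem:decompose} can then contribute.

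We use the standard polyhedral decomposition for an atom $S_B$ \cite{Men83, Lac04}. Each face of $B$ is bounded by a cycle without repeated vertices. There are disjoint discs in $M_{S_B}$, one for each face, which cut it into two balls $P^+$ and $P^-$. We call these discs faces as well. The boundary of each ball is a copy of the projection sphere, and the complement of the faces in it is a regular neighborhood of $B$. The link meets this neighborhood in the co-cores of the edges, and so cuts it into one disc for each vertex.

A face therefore has one \emph{side} for each of its vertices $w_1,\dots,w_r$, listed in a suitable cyclic order. The gluing takes the side at $w_i$ in $P^+$ to the side at $w_{i+1}$ in $P^-$. A path in $\partial M_{S_B}$ that crosses this side projects to a path along the edge $w_iw_{i+1}$.

\begin{lem}\label{lem:atom}
Let $S$ be an atom.
\begin{enumerate}[\rm(a)]
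\item The boundary of every small disc is null-homotopic in $\partial M_S$. In particular, $S$ is essential.
\item Every small annulus $E$ has $[E]=0$.
\item There is a finite set of closed curves in $\wS$ such that each boundary curve of an essential annulus is homotopic in $\wS$ to a power of one of them.
\end{enumerate}
\end{lem}

\begin{proof}
An annulus that is not $\pi_1$-injective is homologous to a pair of small discs, so we need only consider discs and $\pi_1$-injective annuli. Homotope $E$, without increasing $p$, so that $\partial E$ meets the faces as few times as possible. The faces are discs and $M_S$ is aspherical, so we may assume that their preimage in $E$ consists of arcs.

If there are no arcs, then $E$ lies in one ball and must be a disc. Its boundary traces a closed edge path of length at most two in the simple graph $B$, and so is null-homotopic in $\partial M_S$.

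Suppose that there are arcs. A segment of $\partial E$ inside a vertex disc cannot begin and end on the same side of a face, since we could slide it across that side. Hence every outermost piece of $E$ crosses $K$. It follows that the arcs cut $E$ into a chain of discs $E_t$. The chain is cyclic if $E$ is an annulus. If $E$ is a disc, the chain is linear and its two end pieces each cross $K$ once.

Let $f_t$ be the face containing the arc between $E_t$ and $E_{t+1}$. The boundary of $E_t$ runs through two vertex discs $u_t$ and $v_t$, and joins them by two \emph{connections}. Each connection is an arc in a face or, for an end piece, an edge of $B$. By minimality, $f_{t-1}\neq f_t$. The vertices $u_{t+1},v_{t+1}$ are obtained from $u_t,v_t$ by moving both one step around $f_t$ in the same direction.

If $u_t=v_t$ for one $t$, then this holds for all $t$. That is impossible for a disc, since $B$ has no loops. For an annulus it means that $E$ is inessential and $[E]=0$. So we assume that $u_t\neq v_t$. The following observation is the key point.

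\begin{itemize}
\item[$(*)$] If $u_t$ and $v_t$ are not consecutive on $f_t$, then they are not joined by an edge of $B$, and $f_{t-1}=f_{t+1}$.
\end{itemize}

Indeed, the pairs $\{u_t,v_t\}$ and $\{u_{t+1},v_{t+1}\}$ then interleave on the boundary of $f_t$. The second connection of $E_{t+1}$ joins $u_{t+1}$ to $v_{t+1}$ outside $f_t$, so it meets every arc that joins $u_t$ to $v_t$ outside $f_t$. An edge of $B$ has no interior point in common with a face or with another edge, and arcs in faces can meet only if they lie in the same face.

Let $E$ be a disc with first piece $E_0$. The vertices $u_0,v_0$ are joined by the edge $e$ that $\partial E_0$ runs along. By $(*)$ they are consecutive on $f_0$, and since $B$ is simple, $e$ is an edge of $f_0$. We can then slide the segment $\partial E\cap E_0$ across $\partial f_0$ without changing $p$. This contradicts minimality and proves (a).

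Let $E$ be an annulus, and write $a_t$ and $b_t$ for the oriented edges $u_tu_{t+1}$ and $v_tv_{t+1}$. Then $[E]=\pm\sum_t(a_t-b_t)$. There are two cases.

Suppose first that some pair $u_t,v_t$ is joined by an edge. By $(*)$ the pair is consecutive on $f_t$, so the next pair is also joined by an edge. Thus for every $t$ there is an oriented edge $e_t=u_tv_t$, and $f_{t-1},f_t$ are the two faces adjacent to it. As $1$-chains, $e_t+b_t=a_t+e_{t+1}$. Summing over $t$ gives $[E]=0$.

Suppose instead that no pair is joined by an edge. By $(*)$ the faces $f_t$ alternate between two faces $f$ and $f'$, and all the $u_t$ and $v_t$ lie on both. The common vertices of $f$ and $f'$ occur in the same cyclic order around each, up to reversal. At every step, $u_t$ and $v_t$ each move to the next common vertex in the same direction, along the unique edge of $B$ that joins the two. So the two boundary curves of $E$ wind equally often around this cyclic set and use the same edges. Again $[E]=0$, which proves (b).

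In both cases the ball containing $E_t$, together with $(u_t,v_t,f_{t-1},f_t)$, determines the same data for $E_{t+1}$. There are finitely many possible data, so the chain repeats one of finitely many cycles. The cycle determines the boundary curves up to homotopy and powers, which proves (c).
\end{proof}

\begin{lem}\label{lem:sum}
Let $S$ be a Murasugi sum of essential surfaces $S_1$ and $S_2$. Then $S$ is essential, and the class of every small surface in $M_S$ is a sum of classes of small surfaces in $M_{S_1}$ and $M_{S_2}$.
\end{lem}

\begin{proof}
Let $Q$ be the disc complementary to $S_1\cap S_2$ in the summing sphere. Then $M_S=M_{S_1}\cup_Q M_{S_2}$. The link $K$ divides $\partial Q$ into sides, which lie alternately in $K_1=\partial S_1$ and $K_2=\partial S_2$. In $\partial M_{S_i}$, the link $K_i$ agrees with $K$ outside $Q$, and it meets $Q$ in the chords that cut off the sides belonging to $K_i$. An arc in $Q$ between two different sides can therefore be homotoped to cross $K_1\cup K_2$ exactly twice, once near each end.

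Represent the given class by a union $E$ of small surfaces, chosen so that $\partial E$ meets $\partial Q$ as few times as possible. After compressing along $Q$ and discarding spheres, the preimage of $Q$ consists of arcs. No arc has both ends on the same side. Otherwise we could push it into that side and cut $E$ along it, getting a union of small surfaces with the same class and fewer intersections.

Now cut a component $E_0$ of $E$ along its arcs. Each cut raises the Euler characteristic by one and adds two crossings. The indices of the pieces, computed in $M_{S_1}$ and $M_{S_2}$, therefore add up to the index of $E_0$.

Suppose that $E_0$ has at least one arc and that some piece has positive index. Say it lies in $M_{S_1}$. Since $S_1$ is essential, the piece is a disc whose boundary is null-homotopic in $\wS_1$. The sides of $Q$ are disjoint, properly embedded arcs in $\wS_1$, and this null-homotopic loop crosses them. So one of its segments is homotopic into a side, relative to its endpoints. The segments inside $Q$ join different sides, so this segment lies outside $Q$ and belongs to $\partial E_0$. Sliding it across the side contradicts minimality.

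Hence, if $E_0$ has an arc, then $E_0$ and all its pieces have index zero. In every case the pieces are small. Their classes add up to $[E_0]$, because the two copies of each arc cancel in $S_1\cap S_2$. This proves the second assertion.

For the first, apply the same reductions to a disc that violates Definition \ref{defn:small}. When such a disc is cut in two, one of the halves still violates it. The disc has positive index, so it ends up disjoint from $Q$, inside some $M_{S_i}$. Each component of $\wS_i\setminus Q$ is $\pi_1$-injective in $\wS_i$, and we contradict the essentiality of $S_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homology}]
Discs and Hopf bands are essential, and so are atoms by Lemma \ref{lem:atom}. By Lemmas \ref{lem:decompose} and \ref{lem:sum}, the state surface $S$ is essential, as was first shown in \cite{Oza11}. By the same lemmas, the class of a small surface is a sum of classes of small surfaces for the summands. The atoms contribute nothing, and the Hopf bands contribute elements of $\ker\kappa$. Thus
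\begin{equation}\label{eq:kernel}
\kappa([E])=0\quad\text{for every small surface $E$ in $M_S$.}
\end{equation}

Conversely, $\ker\kappa$ is spanned by cycles made of two parallel edges. Two such edges lie in one region between the state circles. The part of $M_S$ below that region is a ball, whose boundary carries the pattern described above for $P^-$ \cite[Chapter 2]{FKP13}. The cycle gives a curve on the boundary of this ball that avoids the faces and crosses $K$ twice. It bounds a product disc whose class is the given cycle.

So the span in question is $\ker\kappa$. Its codimension is $\beta_K$ by \eqref{eq:beta}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $X$ be the exterior of $K$, and let $S$ be the state surface of a $+$-adequate diagram. The diagram is connected because $K$ is hyperbolic. Volumes of hyperbolic links are bounded away from zero, so we may assume that $\beta_K\geq2$. Then $\chi(S)<0$.

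Let $F$ be the frontier of a regular neighborhood of $S$ in $X$. It is two-sided and incompressible, and it cuts $X$ into that neighborhood and $M=M_S$. Let $X^\circ$ be as in Theorem \ref{thm:jt}, with a triangulation having $t\leq C_0\vol(X)$ tetrahedra. We call the removed solid tori \emph{tubes}.

Isotope $F$ to meet the tubes in as few meridian discs as possible, and put $F^\circ=F\cap X^\circ$. Then $F^\circ$ is incompressible in $X^\circ$. Indeed, the boundary of a compressing disc would bound a disc in $F$ that meets the tubes, and exchanging the two discs would reduce the intersection. The boundary of $X^\circ$ consists of tori and no component of $F^\circ$ is an annulus, so $F^\circ$ is also boundary-incompressible. We may therefore isotope it to a normal surface \cite{Mat03}.

\begin{lem}\label{lem:kneser}
There is a universal constant $C_1$ and a decomposition $M=Z\cup W$ into subcomplexes with the following properties.
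\begin{enumerate}[\rm(a)]
\item $b_1(Z)\leq C_1t$.
\item $W$ is an $I$-bundle with $\partial I$-bundle in $F$, and $W\cap Z$ is a union of fibers.
\item Away from $W\cap Z$, the base of $W$ is a surface whose boundary lies under $\partial X$.
\end{enumerate}
\end{lem}

\begin{proof}
The normal discs cut each tetrahedron into \emph{product pieces}, which lie between parallel discs, and at most six other pieces. Each of the other pieces is a polyhedron with a bounded number of cells. Let $Z_1$ be the union of those that lie in $M$. It is a complex with $O(t)$ cells.

A tube is either disjoint from $F$ or is cut by $F$ into slabs $D^2\times I$. Let $Z$ be the union of $Z_1$, the tubes in $M$ that are disjoint from $F$, and the slabs in $M$ that meet $Z_1$. There are $O(t)$ of these tubes and slabs. They are pairwise disjoint in $M$ and are attached along subcomplexes of $Z_1$. The Mayer--Vietoris sequence gives (a).

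Let $W$ be the union of the product pieces in $M$ and the remaining slabs in $M$. The $I$-fibrations of the product pieces agree along their common rectangles. Each remaining slab is attached along an annulus made entirely of such rectangles, so the fibration extends over it. The boundary of a tube disjoint from $F$ meets no product piece. Hence $W$ meets $Z$ only in vertical rectangles and vertical edges. Every other vertical rectangle is either interior to $W$ or contained in $\partial X$. This gives (b) and (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\alpha\in H^1(M)$ restrict to zero on $Z$. Then $\alpha$ comes from
\[ H^1(M,Z)\cong H^1(W,W\cap Z), \]
which is the corresponding relative cohomology group of the base of $W$. A multiple of $\alpha$ is therefore dual to the vertical surface over a co-oriented $1$-manifold in the base, disjoint from the image of $W\cap Z$.

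Each component of this surface is either an annulus with boundary in $F$, or a rectangle with two sides in $F$ and two in $\partial X$. All of these are small. By \eqref{eq:kernel}, the class dual to $\alpha$ lies in $\ker\kappa$. So the kernel of $H^1(M)\to H^1(Z)$ has codimension at least $\beta_K$, and
\[ \beta_K\ \leq\ b_1(Z)\ \leq\ C_1t\ \leq\ C_0C_1\vol(X).\qedhere \]
\end{proof}

\section{Proof of Theorem \ref{thm:positive}}\label{sec:positive}

Throughout this section, $K$ is a hyperbolic link with a positive diagram, $X$ is its exterior, and $S$ is the state surface. We may assume that $\beta_K\geq 2$.

\subsection*{Strategy}
The guts of $S$ may have many components, and each one costs a unit of Euler characteristic. We describe $X$ as a surface bundle in which finitely many level subsurfaces have been replaced by exteriors of atoms. We then move these past one another, and around the bundle, until they form a single cluster. Hyperbolicity forces this process to succeed. It yields a new surface in $X$, to which we apply Theorem \ref{thm:ast}.

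\begin{defn}
Let $Y$ be a $\pi_1$-injective subsurface in the interior of $S$, identified with an orientable atom. The boundary of the exterior $M_Y$ of that atom consists of two copies of $Y$ and the annuli $\partial Y\times I$. The \emph{layer} with \emph{support} $Y$ is obtained from $S\times I$ by replacing $Y\times I$ with $M_Y$. Its top and bottom are copies of $S$.

Given layers $L_1,\dots,L_m$ and a homeomorphism $\phi$ of $S$, glue the top of $L_i$ to the bottom of $L_{i+1}$ by the identity, and the top of $L_m$ to the bottom of $L_1$ by $\phi$. We denote the result by $X(L_1,\dots,L_m;\phi)$.
\end{defn}

The following moves do not change this manifold.
\begin{enumerate}[(i)]
\item Isotope a support.
\item Exchange two consecutive layers with disjoint supports.
\item Replace $(L_1,\dots,L_m)$ by $(\phi L_m,L_1,\dots,L_{m-1})$, where $\phi L$ is the layer $L$ with its support moved by $\phi$.
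\end{enumerate}
By Lemma \ref{lem:atom}(a), the top and bottom of a layer are $\pi_1$-injective in it. Hence every level surface is incompressible in $X(L_1,\dots,L_m;\phi)$.

\begin{lem}\label{lem:stack}
We have $X\cong X(L_1,\dots,L_m;\phi)$, where $\kappa\circ\phi_*=\kappa$ and the supports $Y_i$ satisfy
\begin{equation}\label{eq:span}
\sum_i\kappa\bigl(H_1(Y_i)\bigr)=H_1(\G').
\end{equation}
These properties are preserved by the moves {\rm(i)--(iii)}.
\end{lem}

\begin{proof}
Consider a Murasugi sum $S=S_1\cup S_2$ of oriented surfaces. Its exterior is obtained by gluing $M_{S_1}$ to $M_{S_2}$ along the summing disc, taken in the top of one and the bottom of the other. Attach the product $(S\setminus S_i)\times I$ to each $M_{S_i}$. This does not change the union, and it presents $M_S$ as two cobordisms from $S$ to $S$ stacked one on the other; compare \cite{Gab83}.

By induction and Lemma \ref{lem:decompose}, $M_S$ is a stack with one layer for each atom and one mapping cylinder of a Dehn twist for each Hopf band. The twisting curves lie in $\ker\kappa$, so the twists preserve $\kappa$. Slide the mapping cylinders to the end of the stack and let $\phi$ be their composite. This changes each support by a homeomorphism that preserves $\kappa$, so \eqref{eq:span} follows from Lemma \ref{lem:decompose}. The last assertion is clear.
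\end{proof}

Fix a hyperbolic metric on $S$ with geodesic boundary. Represent each support by the interior of a subsurface with geodesic boundary, or by a closed geodesic if it is an annulus. Two supports \emph{overlap} if they cannot be isotoped to be disjoint. The \emph{span} of a collection of supports is a regular neighborhood of the union of their representatives, with complementary discs filled in.

\begin{lem}\label{lem:connected}
The presentation in Lemma \ref{lem:stack} can be chosen so that the graph recording which supports overlap is connected.
\end{lem}

\begin{proof}
We first show that no support is a boundary-parallel annulus. An annular atom comes from a cycle of length $2k\geq4$. Its exterior is a solid torus, in which the core of the annulus winds $k\geq 2$ times. But a component of $\partial S$ is primitive in its peripheral subgroup, so it is not a proper power in the fundamental group of the hyperbolic manifold $X$.

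Among all presentations reachable by the moves, choose one whose overlap graph has a component $U$ of the largest possible size. Suppose that the set $V$ of remaining layers is not empty. By (i) and (ii), we can put the layers of $U$ last. Applying (iii) to each of them replaces $U$ by $\phi U$, which is still connected. By maximality, no support in $\phi U$ overlaps a support in $V$. Repeating the argument, the same holds for $\phi^nU$ for every $n\geq0$.

The spans of $U\cup\phi U\cup\dots\cup\phi^nU$ form an increasing sequence of essential subsurfaces, so they stabilize up to isotopy. Call the limit $\widehat U$. Then $\phi(\widehat U)$ is isotopic into $\widehat U$, and hence isotopic to it. The supports in $V$ can be made disjoint from $\widehat U$. Since no support is boundary-parallel, some boundary curve of $\widehat U$ is not boundary-parallel in $S$.

The isotopy classes of such curves form a multicurve $c$, which is $\phi$-invariant and disjoint from all the supports in $U\cup V$. The annuli $c\times I$ in the layers close up to embedded tori in $X$; there are no Klein bottles in $S^3$. Let $T$ be one of them. A loop in $T$ either has nonzero intersection number with a level surface, or is a power of a component of $c$. Therefore $T$ is incompressible.

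As $X$ is hyperbolic, $T$ is boundary-parallel. A level surface meets the collar between $T$ and $\partial X$ in incompressible annuli. It crosses $T$ always in the same direction, so none of these annuli has both ends on $T$. Thus a component of $c$ is boundary-parallel in $S$, which is a contradiction.
\end{proof}

\begin{lem}\label{lem:layer}
For each layer $L$ with support $Y$, there is a finite set of \emph{exceptional} curves in $S$ with the following property. Let $E$ be an essential annulus in $L$ with boundary in the top and bottom. Suppose that one of its boundary curves is not homotopic to a power of an exceptional curve. Then $E$ is homotopic into $(S\setminus Y)\times I$, and it runs from the bottom to the top.
\end{lem}

\begin{proof}
Take as exceptional curves the components of $\partial Y$ and the curves given by Lemma \ref{lem:atom}(c). Homotope $E$ to meet $\partial Y\times I$ minimally, so that there are no trivial circles of intersection.

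An outermost inessential arc of intersection could be removed, because the top and bottom are $\pi_1$-injective in both $M_Y$ and $(S\setminus Y)\times I$. If there are spanning arcs, then some piece of $E$ is a small disc in $M_Y$. By Lemma \ref{lem:atom}(a) its boundary is null-homotopic in $\partial M_Y$. Its vertical sides join the top to the bottom, since $E$ is essential, so one of its horizontal sides is homotopic into $\partial Y$. Sliding this side reduces the intersection. So there are no arcs.

If there is an essential circle, consider the piece of $E$ adjacent to the given boundary curve. Extend it along $\partial Y\times I$ to an annulus with both ends in the top and bottom. Whether this annulus lies in $M_Y$ or in the product, the given curve is a power of an exceptional one. The same conclusion holds if $E$ lies entirely in $M_Y$.

Hence $E$ lies in the product, where an essential annulus runs from the bottom to the top.
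\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Take the presentation given by Lemma \ref{lem:connected}, and let $\widehat Y$ be the span of all the supports. It is connected, and $b_1(\widehat Y)\geq\beta_K$ by \eqref{eq:span}. Hence
\begin{equation}\label{eq:chi}
-\chi(\widehat Y)\geq\beta_K-1.
\end{equation}

Let $S'\subset X$ be the bottom of $L_1$. It is incompressible and is not an annulus, so it is boundary-incompressible. Cutting $X$ along $S'$ gives the stack $N=L_1\cup\dots\cup L_m$. Let $W\subset N$ be as in Theorem \ref{thm:ast}.

Let $J$ be a component of $W$, and let $R$ be a component of its horizontal boundary. Since $\chi(R)<0$, there is a closed curve $\gamma$ that fills $R$ and is not a power of an exceptional curve of any layer. The vertical annulus of $J$ over $\gamma$ is essential in $N$. Homotope it to meet the intermediate level surfaces minimally. It is then cut into essential annuli in the layers.

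Apply Lemma \ref{lem:layer} to these annuli one after another, starting at $\gamma$. We find that the annulus crosses the whole stack once, and that $\gamma$ can be homotoped off every support. Therefore $J$ is a product with one end in the bottom of $N$ and one in the top. Moreover, the geodesic representative of $\gamma$ is disjoint from those of the supports. Since $\gamma$ fills $R$, the subsurface $R$ can be isotoped off $\widehat Y$.

The bottom ends of the components of $W$ are thus disjoint essential subsurfaces of $S\setminus\widehat Y$, up to isotopy. It follows that $\chi(W)\geq\chi(S)-\chi(\widehat Y)$. By Theorem \ref{thm:ast} and \eqref{eq:chi},
\[ \vol(X)\ \geq\ v_8\bigl(\chi(W)-\chi(S)\bigr)\ \geq\ -v_8\,\chi(\widehat Y)\ \geq\ v_8(\beta_K-1).\qedhere \]
\end{proof}

\begin{example}\label{ex:sharp}
For $n\geq3$, let $K_n$ be the alternating pretzel link $P(2,\dots,2)$ with $n$ columns, mirrored if necessary so that its all-$+$ state graph is the complete bipartite graph $K_{2,n}$. It is hyperbolic and positive, and $\beta_{K_n}=n-1$. The complement of $K_n$ together with its axis of rotation is an $n$-fold cover of the Whitehead link complement, which has volume $v_8$. Dehn filling decreases volume, so
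\[ (n-2)\,v_8\ \leq\ \vol(S^3\setminus K_n)\ <\ n\,v_8. \]
Hence the constant in Theorem \ref{thm:positive} is optimal.
\end{example}

\section{Bounding the tail by the volume}\label{sec:tail}

Theorem \ref{thm:main} extends from the second stable coefficient to all of them.

\begin{cor}\label{cor:tail}
Fix $V>0$ and $k\geq2$. As $K$ ranges over the hyperbolic $+$-adequate links of volume at most $V$, the first $k$ coefficients of $T_K(q)$ take only finitely many values.
\end{cor}

\begin{proof}
By the work of Armond and Dasbach \cite{AD11, AD17}, $T_K(q)$ is the product of the tails of the alternating links $\partial S_B$, where $B$ runs over the $2$-connected blocks of $\G'$ that contain a cycle. The first Betti numbers of these blocks add up to $\beta_K$, which is at most $CV$ by Theorem \ref{thm:main}. So there are boundedly many blocks, and each is a subdivision of one of finitely many plane graphs.

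It suffices to fix one such graph $H$ and to vary the lengths $\ell_e$ of the paths that replace its edges. The path replacing $e$ is a twist region with $\ell_e$ crossings. The first $k$ coefficients of the tail are determined by the top $k$ coefficients of the Kauffman bracket of the diagram decorated by the $n$th Jones--Wenzl projector, where $n=k-1$. By the fusion formula \cite[Chapter 14]{Lic97}, this bracket equals
\[ \sum_{j}c_j(A)\prod_e\Bigl(\pm A^{\,n^2+2n-2j_e(j_e+1)}\Bigr)^{\ell_e},\qquad 0\leq j_e\leq n, \]
where the rational functions $c_j(A)$ and the signs do not depend on the lengths.

For a $+$-adequate diagram with $c$ crossings and $s$ state circles, the degree of the bracket is $n^2c+2ns$, see \cite{Lee}. Here this equals $(n^2+2n)\sum_e\ell_e$ plus a constant. So once $\ell_e$ exceeds a bound depending only on $H$ and $k$, the terms with $j_e>0$ do not affect the top $k$ coefficients. Those coefficients then depend on $\ell_e$ only through its parity. This leaves finitely many possibilities.
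\end{proof}

The bounds also give obstructions that can be tested without finding any diagram, since they involve only the volume and the ordinary Jones polynomial.

\begin{cor}\label{cor:obstruct}
Let $K$ be a hyperbolic link, and let $b$ be the absolute value of the coefficient that follows the lowest term of its Jones polynomial.
\begin{enumerate}[\rm(a)]
\item If $b>C\vol(S^3\setminus K)$, then $K$ is not $+$-adequate.
\item If $b>1+\vol(S^3\setminus K)/v_8$, then $K$ is not positive.
\end{enumerate}
\end{cor}

\begin{proof}
For a $+$-adequate link we have $b=\beta_K$. Apply Theorems \ref{thm:main} and \ref{thm:positive}.
\end{proof}

\begin{thebibliography}{FKP13}

\bibitem[AD11]{AD11}
C. Armond and O. T. Dasbach, \emph{Rogers--Ramanujan type identities and the head and tail of the colored Jones polynomial}, arXiv:1106.3948.

\bibitem[AD17]{AD17}
C. Armond and O. T. Dasbach, \emph{The head and tail of the colored Jones polynomial for adequate knots}, Proc. Amer. Math. Soc. \textbf{145} (2017), 1357--1367.

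\bibitem[Ago10]{Ago10}
I. Agol, \emph{The minimal volume orientable hyperbolic 2-cusped 3-manifolds}, Proc. Amer. Math. Soc. \textbf{138} (2010), 3723--3732.

\bibitem[Arm13]{Arm13}
C. Armond, \emph{The head and tail conjecture for alternating knots}, Algebr. Geom. Topol. \textbf{13} (2013), 2809--2826.

\bibitem[AST07]{AST07}
I. Agol, P. A. Storm, and W. P. Thurston, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, with an appendix by N. Dunfield, J. Amer. Math. Soc. \textbf{20} (2007), 1053--1077.

\bibitem[AZ]{AZ}
I. Agol and Y. Zhang, \emph{Guts in sutured decompositions and the Thurston norm}, preprint, 2022.

\bibitem[DL06]{DL06}
O. T. Dasbach and X.-S. Lin, \emph{On the head and the tail of the colored Jones polynomial}, Compos. Math. \textbf{142} (2006), 1332--1342.

\bibitem[DL07]{DL07}
O. T. Dasbach and X.-S. Lin, \emph{A volumish theorem for the Jones polynomial of alternating knots}, Pacific J. Math. \textbf{231} (2007), 279--291.

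\bibitem[FKP08]{FKP08}
D. Futer, E. Kalfagianni, and J. S. Purcell, \emph{Dehn filling, volume, and the Jones polynomial}, J. Differential Geom. \textbf{78} (2008), 429--464.

\bibitem[FKP13]{FKP13}
D. Futer, E. Kalfagianni, and J. S. Purcell, \emph{Guts of surfaces and the colored Jones polynomial}, Lecture Notes in Mathematics, vol. 2069, Springer, 2013.

\bibitem[FP16]{FP16}
K. Finlinson and J. S. Purcell, \emph{Volumes of Montesinos links}, Pacific J. Math. \textbf{282} (2016), 63--105.

\bibitem[Gab83]{Gab83}
D. Gabai, \emph{The Murasugi sum is a natural geometric operation}, Contemp. Math. \textbf{20} (1983), 131--143; \emph{II}, Contemp. Math. \textbf{44} (1985), 93--100.

\bibitem[Gia15]{Gia15}
A. Giambrone, \emph{Combinatorics of link diagrams and volume}, J. Knot Theory Ramifications \textbf{24} (2015), 1550001.

\bibitem[GL15]{GL15}
S. Garoufalidis and T. T. Q. L\^e, \emph{Nahm sums, stability and the colored Jones polynomial}, Res. Math. Sci. \textbf{2} (2015), 1--55.

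\bibitem[Juh10]{Juh10}
A. Juh\'asz, \emph{The sutured Floer homology polytope and taut depth-one foliations}, Geom. Topol. \textbf{14} (2010), 1303--1354.

\bibitem[Koj88]{Koj88}
S. Kojima, \emph{Isometry transformations of hyperbolic 3-manifolds}, Topology Appl. \textbf{29} (1988), 297--307.

\bibitem[KR11]{KR11}
T. Kobayashi and Y. Rieck, \emph{A linear bound on the tetrahedral number of manifolds of bounded volume (after J{\o}rgensen and Thurston)}, Contemp. Math. \textbf{560} (2011), 27--42.

\bibitem[Lac04]{Lac04}
M. Lackenby, \emph{The volume of hyperbolic alternating link complements}, with an appendix by I. Agol and D. Thurston, Proc. London Math. Soc. \textbf{88} (2004), 204--224.

\bibitem[Lee]{Lee}
C. R. S. Lee, \emph{Stability properties of the colored Jones polynomial}, arXiv:1409.4457.

\bibitem[Lic97]{Lic97}
W. B. R. Lickorish, \emph{An introduction to knot theory}, Graduate Texts in Mathematics, vol. 175, Springer, 1997.

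\bibitem[LV]{LV}
C. R. S. Lee and R. van der Veen, \emph{Colored Jones polynomials without tails}, arXiv:1806.04565.

\bibitem[Mat03]{Mat03}
S. Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, Springer, 2003.

\bibitem[Men83]{Men83}
W. W. Menasco, \emph{Polyhedra representation of link complements}, Contemp. Math. \textbf{20} (1983), 305--325.

\bibitem[Oza11]{Oza11}
M. Ozawa, \emph{Essential state surfaces for knots and links}, J. Aust. Math. Soc. \textbf{91} (2011), 391--404.

\bibitem[Sto11]{Sto11}
A. Stoimenow, \emph{Coefficients and non-triviality of the Jones polynomial}, J. Reine Angew. Math. \textbf{657} (2011), 1--55.

\end{thebibliography}

\end{document}
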